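\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\eqz}[1]{[\![#1]\!]}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Dense Kazhdan subgroups of diffeomorphism groups]
{Finitely generated dense Kazhdan subgroups of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any closed connected manifold of dimension at least two. We construct a finitely generated simple group of $C^\infty$ diffeomorphisms of $M$ which has Kazhdan's property $(T)$ as a discrete group and is dense in the identity component of $\Diff(M)$. In view of a theorem of Navas, a closed connected manifold therefore carries a faithful smooth action of an infinite discrete Kazhdan group if and only if its dimension is at least two. For surfaces this gives a negative answer to the property $(T)$ version of a question of Fisher. We also obtain, for each $M$, a finitely presented Kazhdan group with continuum many non-conjugate actions on $M$ having dense image. The countable powers of our simple groups have finite Kazhdan sets, in contrast with the groups of bounded sequences studied by Pestov.
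\end{abstract}

\maketitle

\section{Introduction}

If a topological group contains a dense subgroup which has property $(T)$ as a discrete group, then it has a finite Kazhdan set: any finite generating set of the subgroup is one. The classical instance of this situation, which solved the Banach--Ruziewicz problem in high dimensions, is the following.

\begin{theorem}[Margulis \cite{Mar}, Sullivan \cite{Sul}]
For $n\geq5$ the group $SO(n)$ contains a dense finitely generated subgroup with property $(T)$.
\label{th:ms}
\end{theorem}

A number of non locally compact groups are known to have property $(T)$. Among them are the loop groups of $SL_n(\mathbb C)$, $n\geq 3$ (Shalom \cite{Sh1}), the unitary group of $\ell^2$ with the strong topology (Bekka \cite{Bek}), and all Roelcke precompact Polish groups (Ibarluc\'\i a \cite{Iba}, following Tsankov \cite{Tsa}). Pestov \cite{Pes} examined the standard infinite-dimensional groups from this point of view. He showed that the existence of a finite Kazhdan set, called \emph{strong property $(T)$}, is a stronger requirement than property $(T)$ even for minimally almost periodic groups, and he pointed out that a Kazhdan set need not generate a dense subgroup. The conclusion of Theorem \ref{th:ms} stands at the top of this hierarchy.

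The group of orientation-preserving homeomorphisms of the interval, with which the list of examples in \cite{Pes} begins, is Kazhdan only because it has no non-trivial unitary representations \cite{Meg}. We are concerned with the identity component $\Diff_0(M)$ of the Polish group of $C^\infty$ diffeomorphisms of a closed manifold, which has plenty of them. Here the search for a dense Kazhdan subgroup runs into a more basic question, belonging to the Zimmer program: which manifolds carry a faithful smooth action of an infinite discrete Kazhdan group at all?

The known results suggest that in low dimensions such actions are rare. Smooth actions of Kazhdan groups on the circle have finite image (Navas \cite{Nav}). So do actions on a closed connected surface having a finite orbit (Zimmer \cite{Zim}; see \cite{Fis}, Th.~4.6). By Thurston's stability theorem \cite{Th2}, no non-trivial Kazhdan group of diffeomorphisms is supported in a ball, so one cannot implant a local example into a given manifold. As far as we know, the only examples on closed surfaces have been the projective actions of subgroups of $SL_3(\R)$ on the sphere and on the projective plane. Fisher (\cite{Fis}, Question 4.8) asked whether these account for all infinite actions on surfaces of higher rank lattices, or even of all Kazhdan groups. For lattices see \cite{BFH}, and for recent work on measure-preserving actions of Kazhdan groups see \cite{ZP}.

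We prove that the analogue of Theorem \ref{th:ms} holds as soon as the dimension exceeds one.

\begin{theorem}
Let $M$ be a closed connected smooth manifold of dimension at least two. Then $\Diff_0(M)$ contains a finitely generated simple subgroup $\Gamma(M)$ which is dense in the $C^\infty$ topology and has property $(T)$ as a discrete group.
\label{th:main}
\end{theorem}

Together with the theorem of Navas, this answers the basic question.

\begin{corollary}
A closed connected manifold admits a faithful smooth action of an infinite discrete Kazhdan group if and only if its dimension is at least two.
\end{corollary}

In particular, the property $(T)$ version of Fisher's question has a negative answer on every closed surface. Being dense, $\Gamma(M)$ acts minimally and preserves no probability measure, and its generators form a Kazhdan set in $\Diff_0(M)$. Lifting from a surface of genus two, one gets an infinite simple Kazhdan group of diffeomorphisms of the plane. The actions are moreover abundant.

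\begin{corollary}
For every $M$ as in Theorem \ref{th:main} there is a finitely presented Kazhdan group with continuum many homomorphisms to $\Diff_0(M)$ which have dense image and are pairwise non-conjugate by $C^1$ diffeomorphisms.
\label{c:many}
\end{corollary}

For an infinite simple Kazhdan group $\Gamma$, Pestov \cite{Pes} proved that the group $b(\N,\Gamma)$ of sequences with finite range, suitably topologized, has property $(T)$ and no finite Kazhdan set. This disproved a conjecture from \cite{Bek}. He proposed the Polish group $\Gamma^\N$ as a possible metrizable counter-example, leaving its strong property $(T)$ undecided. We can decide it for our groups.

\begin{theorem}
The Polish group $\Gamma(M)^\N$, where $\Gamma(M)$ is discrete, has strong property $(T)$.
\label{th:power}
\end{theorem}

The group $\Gamma(M)$ consists of diffeomorphisms which are locally compositions of integral affine maps and of finitely many maps that do not involve one of the coordinates. Property $(T)$ is established in three steps. First, the action of the affine group of the plane on the space of lines gives relative property $(T)$ for a diffeomorphism that pushes a cube from one face towards the opposite one. Next, we transport compactly supported elements to the two faces and obtain in the limit two families of central operators. Every generator of our local maps, taken in a suitable direction, can be applied at one face while nothing is done at the other. This forces an almost invariant vector to look like a character of the group of the cube, and relative property $(T)$ for that whole group follows. Finally, we show that the projections onto the vectors fixed by the groups of different balls commute, even when the balls overlap.

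The closest earlier result is the theorem of Sauer and Schesler \cite{SS} that the Brin--Thompson groups $nV$, which act on a Cantor set, are Kazhdan for large $n$. Their proof also uses weak limits of group elements, but it proceeds through harmonic cocycles and lets the dimension tend to infinity. Starting from relative property $(T)$ is the method of Shalom \cite{Sh1}. Central limits of asymptotically commuting operators are classical \cite{Sto}, and characters of groups with many elements of small support were studied in \cite{DM}. For finite generation we use an argument of Avila \cite{Avi} and Le Roux--Mann \cite{LM}.

\section{Some facts about Kazhdan groups and diffeomorphisms}

We write $[f,g]=fgf^{-1}g^{-1}$, and $H'$ is the commutator subgroup of $H$.

\subsection{Kazhdan sets}
A subset $Q$ of a topological group is a \emph{Kazhdan set} if there is $\e>0$ such that every continuous unitary representation with a unit vector moved by less than $\e$ by all elements of $Q$ has a non-zero invariant vector. Property $(T)$ means that there is a compact Kazhdan set. A discrete group with property $(T)$ is finitely generated (\cite{BdlHV}, Th.~1.3.1), and is a quotient of a finitely presented group with property $(T)$ (Shalom \cite{Sh2}; \cite{BdlHV}, Sect.~3.4).

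\subsection{Relative property $(T)$}
Let $\pi$ be a unitary representation of a countable group $G$. Let $(\xi_m)$ be an \emph{almost invariant sequence}, that is, a sequence of unit vectors with $\norm{\pi(g)\xi_m-\xi_m}\to0$ for each $g\in G$. We call an orthogonal projection $p$ \emph{large} if $\norm{p\xi_m-\xi_m}\to0$. If $p$ is large, so are $\pi(g)p\pi(g)^*$ and every projection above $p$. A finite product of commuting large projections is large.

A subgroup $H$ has \emph{relative property $(T)$} in $G$ if, for all $\pi$ and $(\xi_m)$, the projection $P_H$ onto the $H$-fixed vectors is large. Equivalently,
\[\sup_{h\in H}\norm{\pi(h)\xi_m-\xi_m}\to0,\]
because $P_H\xi$ lies in the closed convex hull of $\pi(H)\xi$. This agrees with the usual definition \cite{Jol}. (We need this only for normal $H$, where it follows by considering $(1-P_H)\xi_m$.) For $H=G$ it is property $(T)$. The notion passes to subgroups and conjugates of $H$, and to the image of $H$ under a homomorphism from $G$ to another group.

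The only example we take from the literature is the following. The matrices
\[A_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad A_2=\begin{pmatrix}1&0\\2&1\end{pmatrix}\]
freely generate a subgroup $\mathbb F$ of finite index in $SL_2(\Z)$.

\begin{theorem}[see \cite{Bur}; cf.\ \cite{BdlHV}, Sect.~4.2]
The subgroup $\Z^2$ has relative property $(T)$ in $\Z^2\rtimes\mathbb F$.
\label{th:relT}
\end{theorem}

\subsection{Diffeomorphism groups}
Manifolds are smooth, second countable and without boundary. The group $\Diff(X)$ carries the topology of uniform convergence of all derivatives on compact sets, which is a second countable group topology. For an open $U\subseteq X$, let $\Diff_c(U)$ be the subgroup of elements whose support is a compact subset of $U$. Let $\Diff_c^0(U)$ be its normal subgroup of elements isotopic to the identity with compact support in $U$. A \emph{cell} is an open set diffeomorphic to a Euclidean space. We use three standard facts, for which see \cite{Ban}.

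\begin{itemize}
\item[(D1)] If $U$ is connected, $\Diff_c^0(U)$ is simple (Thurston \cite{Th1}). Hence it is perfect, and is generated by time-one maps of compactly supported vector fields.
\item[(D2)] If $U=\bigcup U_i$ with $U_i$ open, the groups $\Diff_c^0(U_i)$ generate $\Diff_c^0(U)$.
\item[(D3)] If $U$ is connected, $Z$ is a compact subset of a cell in $U$, and $W\subseteq U$ is open and non-empty, then $h(Z)\subseteq W$ for some $h\in\Diff_c^0(U)$.
\end{itemize}

A subgroup $H$ of $\Diff(X)$ \emph{approximates} $\Diff_c^0(U)$ if its closure contains that group. The condition $h(Z)\subseteq W$ is open, so in (D3) one can take $h$ from any such $H$. We will do so without comment. Note also that $hgh^{-1}$ depends only on the restriction of $h$ to $\supp g$.

\subsection{Displacement}
The next lemma is a form of an argument of Burago, Ivanov and Polterovich \cite{BIP}.

\begin{lemma}
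Let $B$ be a cell, let a subgroup $H\leq\Diff_c(B)$ approximate $\Diff_c^0(B)$, and let $1\neq h\in H$. Every element of $H'$ is a product of eight elements, alternately conjugate in $H$ to $h$ and to $h^{-1}$. The group $H'$ is perfect and approximates $\Diff_c^0(B)$.
\label{l:eight}
\end{lemma}

\begin{proof}
Some non-empty open set is disjoint from its image under $h$. Given $f,g\in H$, by (D3) some $H$-conjugate $h_1$ of $h$ therefore moves $\supp f\cup\supp g$ off itself. Then
\begin{equation}
[f,g]=[[f,h_1],g],
\label{eq:double}
\end{equation}
which is a product of four factors of the required kind.

It remains to write an arbitrary product $w=w_1\cdots w_l$ of commutators $w_j=[f_j,g_j]$ as a product of two. Let a compact set $Z\subseteq B$ contain the supports of all $f_j,g_j$. There is $s\in H$ with $Z,sZ,\dots,s^lZ$ pairwise disjoint, since this condition is open and holds for some element of $\Diff_c^0(B)$. Write $f^{(j)}=s^jfs^{-j}$ and put $b=\prod_{j=0}^{l-1}(w_{j+1}\cdots w_l)^{(j)}$. Then $[b,s]=w\prod_{j=1}^l(w_j^{-1})^{(j)}$, and so
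\[w=[b,s]\cdot\Bigl[\prod_{j=1}^l f_j^{(j)},\prod_{j=1}^l g_j^{(j)}\Bigr].\]

Since $\Diff_c^0(B)$ is perfect, it is approximated by $H'$ and by $H''$. Thus $H''$ is a non-trivial normal subgroup of $H$, and contains $H'$ by the first assertion.
\end{proof}

\section{Elementary maps}

From now on $n\geq2$. We write points of $\R^n$ as $(x,y)$, where $x=x_1$ and $y=(x_2,\dots,x_n)$. Let $t_i$ be the translation by the basis vector $e_i$, and let $s_{ij}$, $i\neq j$, be the linear map adding $x_j$ to $x_i$.

Put $D=\Diff_c^0(\R^{n-1})$, and $\tilde\phi(x,y)=(x,\phi(y))$ for $\phi\in D$. For a subset $\Phi\subseteq D$ let
\[K_\Phi=\bigl\langle\, \Z^n\rtimes SL_n(\Z),\ \tilde\Phi\,\bigr\rangle\leq\Diff(\R^n),\qquad\text{where }\tilde\Phi=\{\tilde\phi\colon\phi\in\Phi\}.\]
The reflection $(x,y)\mapsto(-x,y)$ normalizes $K_\Phi$. Adjoining it, we get a group $K_\Phi^\pm\supseteq GL_n(\Z)$ whose orientation-preserving part is $K_\Phi$.

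A map from an open subset of $\R^n$ to $\R^n$ is a \emph{$\Phi$-map} if near each point it agrees with an element of $K_\Phi^\pm$. It is \emph{elementary} if it is a $D$-map. Compositions and local inverses of $\Phi$-maps are $\Phi$-maps.

\subsection{Examples}
We need the familiar smooth action of the affine group of the line in which translations have compact support (cf.\ \cite{LM}, Sect.~3). Fix an odd diffeomorphism $\kappa\colon\R\to(-1,1)$ with $\kappa(s)=s$ near $0$ and $\kappa(s)=1-1/\log s$ for large $s$. For $x<1$ close to $1$,
\[\kappa_*(\partial_s)=(1-x)^2e^{-1/(1-x)}\partial_x,\qquad \kappa_*(s\partial_s)=(1-x)^2\partial_x.\]
So $\kappa_*(\partial_s)$ extends by zero to a smooth vector field on $\R$. Call its flow $\tau^t$. Extend $\kappa_*(s\partial_s)$ to a bounded smooth field on $\R$ which vanishes only at $0,\pm1$ and is a polynomial of degree at most two near each of these points. Call its flow $\delta^t$. Both flows preserve $[-1,1]$, and on all of $\R$ we have
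\begin{equation}
\delta^t\tau^s\delta^{-t}=\tau^{e^ts}.
\label{eq:aff}
\end{equation}

\begin{lemma}
Local diffeomorphisms of the following forms are elementary, as are their conjugates by permutations of coordinates:
\begin{enumerate}
\item[(a)] $(x,y)\mapsto(\psi(x),\phi(y))$;
\item[(b)] $(x,y)\mapsto(g_y(x),y)$, where $g_y\in PGL_2(\R)$ is a smooth family of fractional linear maps;
\item[(c)] $(x,y)\mapsto(\delta^{f(y)}(x),y)$ and $(x,y)\mapsto(\tau^{f(y)}(x),y)$, where $f$ is smooth;
\item[(d)] $(x,\theta,z)\mapsto(e^x\cos\theta,e^x\sin\theta,z)$, where $z\in\R^{n-2}$.
\end{enumerate}
\label{l:elem}
\end{lemma}

\begin{proof}
We work near a point $(x_0,y_0)$.

(a) Up to a reflection, every germ of a local diffeomorphism of $\R^{n-1}$ is the germ of an element of $D$. This settles the case $\psi=\id$. As $n\geq2$, the case $\phi=\id$ reduces to it by a permutation of coordinates.

(b) Consider first a shear $\sigma_f(x,y)=(x+f(y),y)$. If $df(y_0)\neq0$, then $f$ is the first component of a local diffeomorphism $\phi$, and $\sigma_f=\tilde\phi^{-1}s_{12}\tilde\phi$ near our point. Every $f$ is a difference of two such functions, so all shears are elementary. Straightening a vector field on the line by means of (a), we deduce:

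\smallskip
$(*)$ if $\mathsf v$ is a vector field with $\mathsf v(x_0)\neq0$, and $f(y_0)=0$, then the map $(x,y)\mapsto(\exp(f(y)\mathsf v)(x),y)$ is elementary near $(x_0,y_0)$.
\smallskip

For a general family we may assume $g_{y_0}=1$ by (a). The Lie algebra of $PGL_2(\R)$ consists of the polynomial fields of degree at most two, and has a basis $\mathsf v_1,\mathsf v_2,\mathsf v_3$ of fields not vanishing at $x_0$. Near $y_0$ we can write $g_y=\prod_j\exp(f_j(y)\mathsf v_j)$ with $f_j$ smooth and $f_j(y_0)=0$, and $(*)$ applies.

(c) For $\delta$ we may assume $f(y_0)=0$ by (a). Use (b) if $x_0\in\{0,\pm1\}$, and $(*)$ otherwise. For $\tau$ we may assume $f>0$ by (a), and then $\tau^{f}=\delta^{\log f}\tau^1\delta^{-\log f}$.

(d) Where $\cos\theta\neq0$, use the following chain of maps of types (a) and (b):
\[(x,\theta)\mapsto(e^x,\theta)\mapsto(e^x\cos\theta,\theta)\mapsto(e^x\cos\theta,\tan\theta)\mapsto(e^x\cos\theta,e^x\sin\theta).\]
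Where $\sin\theta\ne0$, exchange the roles of sine and cosine.
\end{proof}

\subsection{Elementary atlases}

\begin{proposition}
Every closed manifold of dimension $n\geq2$ has a finite atlas with elementary transition maps.
\label{p:atlas}
\end{proposition}

\begin{proof}
Let $\mathsf v$ be the gradient of a Morse function, for a metric that is Euclidean in pairwise disjoint Morse charts around the critical points. In these charts $\mathsf v=\sum\e_jx_j\partial_j$ with $\e_j=\pm1$. Cover the rest of the manifold by finitely many flow boxes, that is, charts in which $\mathsf v=\partial_1$. A transition between two flow boxes is locally of the form $(x+f(y),\phi(y))$, hence elementary. On the part of a Morse chart where, say, $x_1\neq0$, the functions
\[\e_1\log\abs{x_1},\qquad x_j\abs{x_1}^{-\e_1\e_j}\quad(2\leq j\leq n)\]
are local flow box coordinates. They define an elementary map by Lemma \ref{l:elem}(a),(b).
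\end{proof}

\subsection{Approximation}
The first half of the next proof is in the spirit of Anders\'en and Lempert \cite{AL}.

\begin{lemma}
For every cell $B\subseteq\R^n$, the group $K_D\cap\Diff_c(B)$ approximates $\Diff_c^0(B)$.
\label{l:dense}
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the linear span of the complete vector fields whose flows lie in $K_D$. Its closure $\overline{\mathcal V}$, for $C^\infty$ convergence on compact sets, is invariant under $SL_n(\Z)$ and contains $x_2^d\partial_2$ for all $d\geq0$. By Zariski density, the finite-dimensional space of homogeneous polynomial fields of degree $d$ in $\overline{\mathcal V}$ is invariant under $SL_n(\R)$. It therefore contains $\ell^dw$ for every linear form $\ell$ and every constant field $w$ with $\ell(w)=1$. These span all homogeneous polynomial fields of degree $d$. So $\overline{\mathcal V}$ contains every smooth vector field.

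Let $\mathsf v$ be a compactly supported field. On a given compact set, its time-one map is a $C^\infty$ limit of time-one maps of sums $\mathsf v_1+\dots+\mathsf v_l$, where the flow of each $\mathsf v_j$ lies in $K_D$. By the Lie--Trotter formula, the time-one map of such a sum is the limit of
\[\bigl(\exp(\mathsf v_1/N)\cdots\exp(\mathsf v_l/N)\bigr)^N\in K_D\]
on compact subsets of its domain. The derivatives converge as well, as one sees by prolonging the fields to jet spaces. By (D1), $K_D$ approximates $\Diff_c^0(\R^n)$.

Next we find a non-trivial compactly supported element. Conjugate some $\tilde\psi\neq1$ by a matrix in $SL_n(\Z)$ taking $e_1$ to $e_1+e_2$, and call the result $b$. Its support is within bounded distance of the line $\R(e_1+e_2)$. Choose $\phi\in D$ so that $\tilde\phi$ takes some point of $\supp b$ out of $\supp b$. Then $g=[\tilde\phi,b]\neq1$. The set $Z=\supp\tilde\phi\cap\supp b$ is compact, and $\supp g\subseteq Z\cup\tilde\phi Z\cup bZ$. After a conjugation in $K_D$, we may assume $\supp g\subseteq B$.

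If $f\in\Diff_c^0(B)$ and $k_j\to f$ with $k_j\in K_D$, then $k_jgk_j^{-1}$ is eventually supported in $B$ and tends to $fgf^{-1}$. So the closure of $K_D\cap\Diff_c(B)$ contains the group generated by all these $fgf^{-1}$. That group meets $\Diff_c^0(B)$ in a normal subgroup, which is non-trivial as it contains all $[f,g]$. Now apply (D1).
\end{proof}

\subsection{Passing to finitely many generators}

\begin{lemma}
For each countable $\Phi_0\subseteq D$ there is a finite $\Phi\subseteq D$ with $K_{\Phi_0}\subseteq K_\Phi$.
\label{l:schreier}
\end{lemma}

\begin{proof}
We follow \cite{LM}, Sect.~3. The integer translates of $B=(-1,1)^{n-1}$ cover $\R^{n-1}$, so by (D2) we may assume $\Phi_0\subseteq\Diff_c^0(B)$. Consider pairs of flows $u^s,v^t$ with compact support in $B$ satisfying $v^tu^sv^{-t}=u^{e^ts}$. Pairs with $u^1\neq1$ are obtained from $\tau$ and $\delta$ by cutting off and rescaling. By (D1) the elements $u^1$ generate $\Diff_c^0(B)$, so we may assume that $\Phi_0=\{\phi_1,\phi_2,\dots\}$ consists of such elements. Since $[v^t,u^s]=u^{(e^t-1)s}$, each $\phi_j$ is a power of a commutator $[a_j,b_j]$, where $a_j,b_j\in\Diff_c^0(B)$ are as close to the identity as we wish.

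Choose $g\in D$ with the sets $g^jB$, $j\in\Z$, pairwise disjoint, and $h\in D$ with the sets $h^j(\supp g)$, $j\in\Z$, pairwise disjoint. If $a_j,b_j$ are small enough, the products
\[a=\prod_{j\geq1}g^ja_jg^{-j},\qquad b=\prod_{j\geq1}h^jb_jh^{-j}\]
converge in the $C^\infty$ topology to compactly supported maps $C^1$-close to the identity, hence to elements of $D$. The maps $g^{-j}ag^j$ and $h^{-j}bh^j$ restrict to $a_j$ and $b_j$ on $B$, and no point outside $B$ is moved by both. Their commutator is therefore $[a_j,b_j]$. Take $\Phi=\{a,b,g,h\}$.
\end{proof}

Call a set $\Phi\subseteq D$ \emph{ample} if
\begin{itemize}
\item[(A1)] $K_\Phi\cap\Diff_c(U)$ approximates $\Diff_c^0(U)$ for every open $U\subseteq\R^n$, and
\item[(A2)] $K_\Phi$ contains $\tilde\phi$ for some $\phi\in D$ with $\phi(y)=y/2$ near $0$.
\end{itemize}

\begin{proposition}
For every countable family of elementary maps there is a finite ample set $\Phi$ such that all of them are $\Phi$-maps.
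\label{p:ample}
\end{proposition}

\begin{proof}
By the Lindel\"of property, an elementary map involves only countably many elements of $D$. By Lemma \ref{l:dense} and second countability, countably many further elements give (A1) for all balls with rational centre and radius, and then for all $U$ by (D2). One more element gives (A2). All the requirements survive an enlargement of $K_\Phi$, so Lemma \ref{l:schreier} completes the proof.
\end{proof}

\section{The groups $\Gamma(U)$}

In this section $\Phi$ is a finite ample set and $K=K_\Phi$. Let $X$ be an $n$-manifold with a countable atlas whose transitions are $\Phi$-maps. One can then speak of $\Phi$-maps between open subsets of such manifolds. For an open $U\subseteq X$, let $F(U)$ be the group of all $\Phi$-maps in $\Diff_c(U)$, and put
\[\Gamma(U)=\bigl\langle F(B)'\colon B\subseteq U\text{ is a cell}\bigr\rangle.\]
These groups are countable, because an element of $F(U)$ is described by finitely many basic open sets, charts and elements of $K_\Phi^\pm$. For a cell $B$ we have $\Gamma(B)=F(B)'$. An injective $\Phi$-map $\iota$ defined on $U$ conjugates $\Gamma(U)$ onto $\Gamma(\iota U)$.

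\subsection{Density, fragmentation and simplicity}
The arguments here are of a well-known kind, cf.\ \cite{Eps}.

\begin{proposition}
Let $U\subseteq X$ be open and non-empty.
\begin{enumerate}
\item[(a)] $\Gamma(U)$ is a dense subgroup of $\Diff_c^0(U)$.
\item[(b)] If $U=\bigcup U_i$ with $U_i$ open, then the groups $\Gamma(U_i)$ generate $\Gamma(U)$.
\item[(c)] If $U$ is connected, then $\Gamma(U)$ is perfect and simple.
\end{enumerate}
\label{p:gamma}
\end{proposition}

\begin{proof}
(a) If a cell $B$ is relatively compact in the domain of a chart, then $F(B)$ approximates $\Diff_c^0(B)$ by (A1). So does $F(B)'$, by perfectness of $\Diff_c^0(B)$. By (D2), $\Gamma(U)$ approximates $\Diff_c^0(U)$. For any cell $B$, Lemma \ref{l:eight} with $H=\Diff_c(B)$ and $h\in\Diff_c^0(B)$ gives $F(B)'\subseteq H'\subseteq\Diff_c^0(B)$.

(b) The group $H$ generated by the $\Gamma(U_i)$ approximates $\Diff_c^0(U)$ by (a) and (D2). Let $B\subseteq U$ be a cell and $f,g\in F(B)$. Some $h\in H$ takes $\supp f\cup\supp g$ into a cell contained in one of the sets $B\cap U_i$. Then $h[f,g]h^{-1}\in\Gamma(U_i)$, and so $[f,g]\in H$.

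(c) For each cell $W$ the group $\Gamma(W)=F(W)'$ is perfect, by (a) and Lemma \ref{l:eight}. Hence $\Gamma(U)$ is perfect. Let $h\neq1$ belong to a normal subgroup $N$ of $\Gamma(U)$, and let $W\subseteq U$ be a cell with $hW\cap W=\emptyset$. By \eqref{eq:double}, $N$ contains $\Gamma(W)'=\Gamma(W)$. By (D3), every commutator $[f,g]$ as in (b) is conjugate in $\Gamma(U)$ to an element of $\Gamma(W)$. So $N=\Gamma(U)$.
\end{proof}

\subsection{The group of the Euclidean space}
Put $\Lambda=\Gamma(\R^n)=F(\R^n)'$. This group is normalized by every diffeomorphism of $\R^n$ that is a $\Phi$-map, in particular by $K$ and by the permutations of coordinates.

\begin{lemma}
$\Lambda\subseteq K$.
\label{l:inK}
\end{lemma}

\begin{proof}
By Lemma \ref{l:eight}, it is enough to show that the non-trivial subgroup $K_c=K\cap\Diff_c(\R^n)$ is normal in $F(\R^n)$. Given $f\in F(\R^n)$, cover $\R^n$ by open sets $U_i$ on which $f$ agrees with elements $k_i\in K$. Let $H$ be generated by the groups $K\cap\Diff_c(U_i)$. By (A1) and (D2), $H$ approximates $\Diff_c^0(\R^n)$. So every element of $K_c$ can be conjugated into some $K\cap\Diff_c(U_i)$ by an element of $H$, whence $H=K_c$. For $g\in K\cap\Diff_c(U_i)$ we have $fgf^{-1}=k_igk_i^{-1}\in K_c$.
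\end{proof}

\begin{lemma}
Let $V\subseteq\R^n$ be a cell, let $\iota\colon V\to\R^n$ be an injective orientation-preserving $\Phi$-map, and let $Z\subseteq V$ be compact. Then some element of $\Lambda$ agrees with $\iota$ on $Z$.
\label{l:ext}
\end{lemma}

\begin{proof}
Let $K_0$ consist of those $k\in K$ which agree on each compact set with some element of $\Lambda$. It is a normal subgroup of $K$. We first show that $K_0=K$.

Suppose that $k\in K$ is the identity on a non-empty open set $W$. Given a compact set $Z_1$, take $d\in\Lambda$ with $d^{-1}Z_1\subseteq W$. Then $[k,d]\in\Lambda$ agrees with $k$ on $Z_1$, so $k\in K_0$. It follows that $K_0$ contains every element of $K$ of the form $\tilde\phi$ with $\phi\in D$. It also contains every element of $K$ that agrees with a member of $K_0$ on a non-empty open set. For $\phi$ as in (A2), the commutator $[s_{12},\tilde\phi]\in K_0$ equals $s_{12}^{-1}$ near the origin. Thus $s_{12}\in K_0$. Since $s_{12}$ normally generates $\Z^n\rtimes SL_n(\Z)$, we get $K_0=K$.

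Consequently $\iota$ agrees with some $\gamma\in\Lambda$ on a non-empty open set $W\subseteq V$. Take $h\in\Gamma(V)$ with $hZ\subseteq W$. Then $\iota h^{-1}\iota^{-1}\in\Gamma(\iota V)\subseteq\Lambda$, and $(\iota h^{-1}\iota^{-1})\gamma h$ agrees with $\iota$ on $Z$.
\end{proof}

\section{Relative property $(T)$ for translations of the cube}

We now describe countably many elementary maps, and only afterwards choose $\Phi$.

\subsection{The cube}
Let $C=(-1,1)^n$. Let $c'\colon\R^{n-1}\to(-1,1)^{n-1}$ and $c\colon\R^n\to C$ be given by $\kappa$ in each coordinate. Fix a compactly supported smooth function $\beta$ on $\R^{n-1}$ with $\sum_{v\in\Z^{n-1}}\beta(y-v)=1$. Let $S_0$ be the finite set consisting of $t_1,\dots,t_n$ and of the shears
\[\sigma_f(x,y)=(x+f(y),y),\qquad f\in\{\beta,x_2\beta,\dots,x_n\beta\}.\]
For $a\in S_0\cup\tilde D$, the diffeomorphism $cac^{-1}$ of $C$ extends to a diffeomorphism $\bar a$ of $\R^n$ as follows.
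\begin{itemize}
\item For $a=t_j$, the map $\bar a$ applies $\tau^1$ to the $j$-th coordinate.
\item For $a=\sigma_f$, put $\bar a(x,y)=(\tau^{\bar f(y)}(x),y)$, where $\bar f$ is $f\circ c'^{-1}$ extended by zero.
\item For $a=\tilde\phi$, put $\bar a=\tilde\psi$, where $\psi$ is $c'\phi c'^{-1}$ extended by the identity.
\end{itemize}
Each $\bar a$ preserves the orientation, the closed cube $\overline C$, and its face $\{x=-1\}$. All these maps are elementary by Lemma \ref{l:elem}.

\subsection{The annulus}
Let $S^1$ be the unit circle in $\R^2$. Identify $Y=\R\times S^1\times\R^{n-2}$ with an open subset of $\R^n$ by $(x,u,z)\mapsto(e^xu,z)$. By Lemma \ref{l:elem}(d), we may check that a map is elementary in the local coordinates $(x,\theta,z)$, where $u=(\cos\theta,\sin\theta)$.

Fix a compactly supported smooth function $\chi$ on $\R^{n-2}$ equal to $1$ on $[-1,1]^{n-2}$. (If $n=2$, there is no $z$ and $\chi=1$.) For $v\in\R^2$ and $A\in SL_2(\R)$, with $A^\vee$ the inverse transpose of $A$, define elementary diffeomorphisms of $Y$ by
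\begin{align*}
L_v(x,u,z)&=\bigl(\tau^{\chi(z)\langle v,u\rangle}(x),\,u,\,z\bigr),\\
R_A(x,u,z)&=\bigl(\delta^{-\log\abs{A^\vee u}}(x),\,A^\vee u/\abs{A^\vee u},\,z\bigr).
\end{align*}
These formulas compactify the action of affine maps on oriented lines in the plane. Both $L$ and $R$ are group actions. Since $\langle Av,A^\vee u\rangle=\langle v,u\rangle$, relation \eqref{eq:aff} gives
\begin{equation}
R_AL_vR_A^{-1}=L_{Av}.
\label{eq:semi}
\end{equation}
The compact set $Y_0=[-1,1]\times S^1\times\supp\chi$ is invariant under every $R_A$ and contains the support of every $L_v$.

Consider the matrices $A$ for which $R_A$ agrees on $Y_0$ with a compactly supported elementary diffeomorphism of $Y$. They form a normal subgroup of $SL_2(\R)$. This subgroup contains the rotation by any angle $\alpha$: use the map $(x,\theta+\alpha\chi_1(x,z),z)$, where $\chi_1$ has compact support and equals $1$ on $[-1,1]\times\supp\chi$. So it is all of $SL_2(\R)$. Fix compactly supported elementary diffeomorphisms $b_1,b_2$ of $Y$ agreeing with $R_{A_1},R_{A_2}$ on $Y_0$. Extend them, and the maps $L_v$, by the identity to $\R^n$.

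Finally, on the cell $\R\times(-\pi/2,\pi/2)\times\R^{n-2}$, which contains $\overline C$, define
\[\jmath(x,\theta,z)=\bigl(\delta^{\log\cos\theta}(x),\,(\cos\theta,\sin\theta),\,z\bigr)\in Y\subseteq\R^n.\]
This is an injective orientation-preserving elementary map. By \eqref{eq:aff},
\begin{equation}
L_{(1,0)}\circ\jmath=\jmath\circ\bar t_1\quad\text{on }\overline C.
\label{eq:conj}
\end{equation}

\subsection{The choice of $\Phi$}
\label{ss:choice}
By the \emph{model maps} we mean
\[c,\quad \id\times c',\quad a\text{ and }\bar a\ \ (a\in S_0),\quad L_v\ \ (v\in\tfrac12\Z^2),\quad b_1,\quad b_2,\quad\jmath.\]
None of them depends on $\Phi$. For the rest of the paper, $\Phi$ is a finite ample set for which all model maps are $\Phi$-maps. It exists by Proposition \ref{p:ample}.

For $a\in\tilde\Phi$ the extension $\bar a$ is then automatically a $\Phi$-map. Indeed, it equals $(\id\times c')\,a\,(\id\times c')^{-1}$ on $\R\times(-1,1)^{n-1}$, and it is the identity near every other point. This is what allows the construction to close up with finitely many generators.

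\begin{proposition}
For each $i\leq n$ there is $T_i\in\Lambda$ such that $T_i\circ c=c\circ t_i$ and $\langle T_i\rangle$ has relative property $(T)$ in $\Lambda$.
\label{p:T}
\end{proposition}

\begin{proof}
Take $d\in\Lambda$ with $d^{-1}Y_0$ disjoint from the supports of $b_1$ and $b_2$. Then $b_j'=[b_j,d]\in\Lambda$ agrees with $R_{A_j}$ on $Y_0$. By \eqref{eq:semi}, it conjugates $L_v$ to $L_{A_jv}$. Moreover
\[L_{(1,0)}=[b_1',L_{(0,1/2)}]\in\Lambda,\qquad L_{(0,1)}=[b_2',L_{(1/2,0)}]\in\Lambda.\]
As $\mathbb F$ is free, $v\mapsto L_v$ and $A_j\mapsto b_j'$ define a homomorphism $\Z^2\rtimes\mathbb F\to\Lambda$. By Theorem \ref{th:relT}, $\langle L_{(1,0)}\rangle$ has relative property $(T)$ in $\Lambda$.

Lemma \ref{l:ext} gives $\gamma\in\Lambda$ equal to $\jmath$ on $\overline C$. By \eqref{eq:conj}, $T_1=\gamma^{-1}L_{(1,0)}\gamma$ is as required. The other $T_i$ are its conjugates by permutations of coordinates, which normalize $\Lambda$ and commute with $c$.
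\end{proof}

\section{Relative property $(T)$ for the group of the cube}

Put $S_1=S_0\cup\tilde\Phi$, and let $S_i$ be the conjugate of $S_1$ by the transposition of $x_1$ and $x_i$. The set $S_i$ is finite and contains $t_1,\dots,t_n$. Its elements normalize $\Lambda$ and commute with $t_i$.

\begin{lemma}
For each $a\in S_i$ there are $k\in\Lambda$ and $0<\alpha<1$ such that $k=cac^{-1}$ on $C\cap\{x_i>\alpha\}$ and $k=\id$ on $C\cap\{x_i<-\alpha\}$.
\label{l:faces}
\end{lemma}

\begin{proof}
We may assume $i=1$. By Lemma \ref{l:ext}, some $\gamma\in\Lambda$ agrees with $\bar a$ on $\overline C$. Take $d\in\Gamma(\{x>0\})$ such that $d^{-1}$ moves $\overline C\cap\{x\geq1/2\}$ off the support of $\gamma$. Then $k=\gamma d\gamma^{-1}d^{-1}$ equals $\gamma$ on $\overline C\cap\{x\geq1/2\}$. If $w\in\overline C$ is close enough to the face $\{x=-1\}$, then $w$ and $\gamma^{-1}w$ both have negative first coordinate. So both are fixed by $d$, and $k(w)=w$.
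\end{proof}

\begin{lemma}
A function on $\Lambda$ that is invariant under conjugation by $S_1\cup\dots\cup S_n$ is constant on the conjugacy classes of $\Lambda$.
\label{l:class}
\end{lemma}

\begin{proof}
Let $G$ be the group of those diffeomorphisms of $\R^n$ which normalize $\Lambda$ and preserve the function. Elements of $\Lambda$ have compact support, so a diffeomorphism that agrees on each compact set with some element of $G$ is itself in $G$. The functions $f$ with $\sigma_f\in G$ form an additive group invariant under integer translations. The locally finite sum
\[x_j=\sum_{v=(v_2,\dots,v_n)\in\Z^{n-1}}\bigl((x_j-v_j)\beta(y-v)+v_j\beta(y-v)\bigr)\]
now shows that $s_{1j}\in G$ for $j\geq2$. Using $S_i$ in place of $S_1$, we get all $s_{ij}$. As $G$ also contains $\Z^n$ and $\tilde\Phi$, it contains $K_\Phi$, and hence $\Lambda$ by Lemma \ref{l:inK}.
\end{proof}

\begin{theorem}
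The subgroup $\Gamma(C)=c\Lambda c^{-1}$ has relative property $(T)$ in $\Lambda$.
\label{th:cube}
\end{theorem}

\begin{proof}
Let $\pi$ be a unitary representation of $\Lambda$ with an almost invariant sequence $(\xi_m)$. Put $\rho(g)=\pi(cgc^{-1})$ for $g\in\Lambda$, and let $\mathcal Z$ be the centre of the von Neumann algebra generated by $\rho(\Lambda)$. Let $P_i$ be the projection onto the $\pi(T_i)$-fixed vectors. By Proposition \ref{p:T}, $P_i$ is large and $\pi(T_i)\rho(g)\pi(T_i)^*=\rho(t_igt_i^{-1})$.

\smallskip
\emph{Step 1: limits at the faces.} Fix a non-principal ultrafilter $\omega$ on $\N$, and define the weak operator limits
\[E_i^\pm(g)=\lim_{l\to\omega}\frac1l\sum_{j=1}^l\rho\bigl(t_i^{\pm j}gt_i^{\mp j}\bigr),\qquad g\in\Lambda.\]
These are contractions. For any $h\in\Lambda$, all but finitely many of the translates $t_i^{\pm j}(\supp g)$ miss $\supp h$. Hence $E_i^\pm(g)\in\mathcal Z$. The mean ergodic theorem for $\pi(T_i)^{\pm1}$ gives
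\begin{equation}
E_i^+(g)P_i=P_i\rho(g)P_i=E_i^-(g)P_i.
\label{eq:ergodic}
\end{equation}

For maps $E,E'\colon\Lambda\to\mathcal Z$, let $\eqz{E=E'}$ denote the projection onto
\[\bigcap_{g\in\Lambda}\ker\bigl(E(g)-E'(g)\bigr).\]
All projections of this form belong to $\mathcal Z$, so they commute with one another. For $a$ normalizing $\Lambda$ we write $E\circ a$ for the map $g\mapsto E(aga^{-1})$. By \eqref{eq:ergodic}, $\eqz{E_i^+=E_i^-}$ lies above $P_i$ and is therefore large.

\smallskip
\emph{Step 2: acting at one face only.} Let $a\in S_i$, and let $k$ be given by Lemma \ref{l:faces}. Fix $g\in\Lambda$. For large $j$ the set $c(t_i^j\supp g)$ lies in $\{x_i>\alpha\}$, and $c(t_i^{-j}\supp g)$ lies in $\{x_i<-\alpha\}$. Since $a$ commutes with $t_i$, it follows that
\[\pi(k)E_i^+(g)\pi(k)^*=E_i^+(aga^{-1}),\qquad \pi(k)E_i^-(g)\pi(k)^*=E_i^-(g).\]
The element $k$ does not depend on $g$. So the projection
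\[\eqz{E_i^+\circ a=E_i^-}=\pi(k)\eqz{E_i^+=E_i^-}\pi(k)^*\]
is large. Its product with $\eqz{E_i^+=E_i^-}$ is large as well, and lies below $\eqz{E_i^+\circ a=E_i^+}$. From now on we write $E_i$ for $E_i^+$. We have shown that the finite product
\[p=\prod_{i=1}^n\prod_{a\in S_i}\eqz{E_i\circ a=E_i}\in\mathcal Z\]
is large.

\smallskip
\emph{Step 3: comparing the directions.} Let $q=\prod_{i,j}\eqz{E_i\circ t_j=E_i}$, so that $p\leq q$. Translations commute, and therefore
\[\pi(T_1)E_i(g)\pi(T_1)^*=E_i(t_1gt_1^{-1}).\]
Thus conjugation by $\pi(T_1)$ permutes the operators $E_i(t_jgt_j^{-1})-E_i(g)$, $g\in\Lambda$, and hence fixes $q$. By the definition of $q$, it then fixes each $qE_i(g)$ too. So $q$ and $qE_i(g)$ commute with $P_1$. Using \eqref{eq:ergodic} for the first direction, we obtain
\begin{align*}
qE_i(g)P_1=qP_1E_i(g)P_1&=\lim_{l\to\omega}\frac1l\sum_{j=1}^l qP_1\rho(t_i^jgt_i^{-j})P_1\\
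&=\lim_{l\to\omega}\frac1l\sum_{j=1}^l qE_1(t_i^jgt_i^{-j})P_1=qE_1(g)P_1.
\end{align*}
In particular $pE_i(g)P_1=pE_1(g)P_1$ for all $i$ and $g$.

\smallskip
\emph{Step 4: a class function.} Put $\eta_m=P_1\xi_m$ and
\[\varphi_m(g)=\langle pE_1(g)\eta_m,\eta_m\rangle,\qquad g\in\Lambda.\]
By Step 3, any $E_i$ may be used here in place of $E_1$. By the definition of $p$, the function $\varphi_m$ is thus invariant under conjugation by every $S_i$. It is a class function by Lemma \ref{l:class}. On the other hand, \eqref{eq:ergodic} gives $\langle E_1(g)\eta_m,\eta_m\rangle=\langle\rho(g)\eta_m,\eta_m\rangle$. As $p$ and $P_1$ are large,
\[\sup_{g\in\Lambda}\bigl\lvert\varphi_m(g)-\langle\rho(g)\xi_m,\xi_m\rangle\bigr\rvert\leq\e_m:=\norm{\eta_m-p\eta_m}+2\norm{\eta_m-\xi_m}\to0.\]
Fix $1\neq h\in\Lambda$. For every conjugate $h_1$ of $h$ in $\Lambda$ we get
\[\norm{\rho(h_1)\xi_m-\xi_m}^2\leq\norm{\rho(h)\xi_m-\xi_m}^2+4\e_m.\]
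Lemma \ref{l:eight}, applied to the perfect group $\Lambda$, now yields
\[\sup_{g\in\Lambda}\norm{\rho(g)\xi_m-\xi_m}\leq8\bigl(\norm{\rho(h)\xi_m-\xi_m}^2+4\e_m\bigr)^{1/2}\to0.\qedhere\]
\end{proof}

\section{$\Gamma(M)$ has property $(T)$}

Let $M$ be a closed connected manifold of dimension $n\geq2$, with an atlas as in Proposition \ref{p:atlas}. Choose $\Phi$ as in Subs.\ \ref{ss:choice}, requiring in addition that the transition maps be $\Phi$-maps. This defines the group $\Gamma(M)$.

Given a unitary representation $\pi$ of $\Gamma(M)$ and an open $U\subseteq M$, let $P_U$ be the projection onto the $\Gamma(U)$-fixed vectors. It decreases as $U$ grows, and $\pi(\gamma)P_U\pi(\gamma)^*=P_{\gamma U}$. By a \emph{ball} we mean the interior of a smoothly embedded closed $n$-dimensional disc. The following lemma plays the part that bounded generation plays in \cite{Sh1}.

\begin{lemma}
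If $U$ is open and $V$ is a ball, then $P_UP_V=P_VP_U=P_{U\cup V}$.
\label{l:commute}
\end{lemma}

\begin{proof}
It is enough to show that $P_V$ preserves the range of $P_U$. The two projections then commute, and their product is $P_{U\cup V}$ by Proposition \ref{p:gamma}(b). So let $\eta$ be fixed by $\Gamma(U)$. By the same proposition, it suffices to find, for each $w\in U$, an open set $W$ with $w\in W\subseteq U$ such that $\Gamma(W)$ fixes $P_V\eta$.

If $w\in V$, take $W=U\cap V$. If $w\notin\overline V$, take $W=U\setminus\overline V$, so that $\Gamma(W)$ commutes with $P_V$ and fixes $\eta$.

Let $w\in\partial V$. In suitable coordinates around $w$ we have $V=\{x_1>0\}$. Take a bump function $f\geq0$ with small support in $U$ and $f(w)>0$. The time-one map $h\in\Diff_c^0(U)$ of $f\partial_1$ satisfies $hV\subseteq V$ and $w\notin h\overline V$. For every open $V_0$ with closure in $V$, density gives $\gamma\in\Gamma(U)$ with $\gamma V_0\subseteq hV$. As $\gamma$ fixes $\eta$,
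\[\norm{P_{hV}\eta}\leq\norm{P_{\gamma V_0}\eta}=\norm{P_{V_0}\eta}.\]
When $V_0$ increases to $V$, the groups $\Gamma(V_0)$ exhaust $\Gamma(V)$, and $P_{V_0}$ decreases strongly to $P_V$. Thus $\norm{P_{hV}\eta}\leq\norm{P_V\eta}$. But $P_{hV}\geq P_V$, so $P_{hV}\eta=P_V\eta$. This vector is fixed by $\Gamma(W)$ for $W=U\setminus h\overline V$, because $\Gamma(W)$ commutes with $P_{hV}$ and fixes $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{p:gamma}, the countable group $\Gamma(M)$ is simple and dense in $\Diff_0(M)$.

Compose $c$ with an element of $\Lambda$ taking $\overline C$ into the image of a chart, and then with the inverse of that chart. The result is an injective $\Phi$-map $\iota\colon\R^n\to M$, which induces a homomorphism $\Lambda\to\Gamma(M)$. By Theorem \ref{th:cube}, $\Gamma(\iota C)$ has relative property $(T)$ in $\Gamma(M)$. The translates of $\iota C$ under $\Gamma(M)$ cover $M$. So there is a finite cover of $M$ by balls $V_1,\dots,V_r$ such that each $\Gamma(V_i)$ has relative property $(T)$ in $\Gamma(M)$.

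For any almost invariant sequence, the projections $P_{V_i}$ are large. By Lemma \ref{l:commute} they commute and their product is $P_M$. Hence $P_M$ is large. This shows that $\Gamma(M)$ has property $(T)$, and in particular is finitely generated.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:many}]
For a countable group $G$ of diffeomorphisms of $M$, let $\Sigma(G)$ be the set of those $\lambda>1$ for which some element of $G$ has a fixed point with derivative $\lambda\cdot\id$. Such fixed points are isolated, so $\Sigma(G)$ is countable. It is invariant under $C^1$ conjugacy.

Given $\lambda>1$, the homothety of $\R^n$ with ratio $\lambda$ is elementary, and we can choose $\Phi$ so that it is a $\Phi$-map too. Then $\lambda\in\Sigma(\Gamma(M))$, by Lemma \ref{l:ext} and the embedding $\iota$ above. So the construction produces continuum many pairwise non-conjugate dense Kazhdan subgroups. Each of them is a quotient of a finitely presented Kazhdan group. There are only countably many finitely presented groups, so one of them maps onto continuum many of these subgroups.
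\end{proof}

\section{$\Gamma(M)^\N$ has a finite Kazhdan set}

\begin{proof}[Proof of Theorem \ref{th:power}]
Write $\Gamma=\Gamma(M)$, and let $\Delta\colon\Gamma\to\Gamma^\N$ be the diagonal embedding. Fix a ball $W\subseteq M$. By (D3) there is $\mathbf h=(h_j)\in\Gamma^\N$ such that the sets $h_jW$ are pairwise disjoint. We claim that $Q=\Delta(S)\cup\{\mathbf h\}$ is a Kazhdan set, where $S$ is a finite generating set of $\Gamma$.

Suppose not. Taking a direct sum, we get a continuous unitary representation $\pi$ of $\Gamma^\N$ without non-zero invariant vectors, and unit vectors $\xi_m$ with $\norm{\pi(g)\xi_m-\xi_m}\to0$ for $g\in Q$. Call a set $A\subseteq\Gamma^\N$ \emph{negligible} if this convergence holds uniformly in $g\in A$. Finite products, inverses and closures of negligible sets are negligible. So is $\Delta(\Gamma)$, by property $(T)$.

Fix $1\neq b\in\Gamma(W)$. Given $(f_j)\in\Gamma(W)^\N$ and $l\in\N$, put $f=\prod_{j\leq l}h_jf_jh_j^{-1}\in\Gamma$. For $j\leq l$, the $j$-th coordinate of $\mathbf h^{-1}\Delta(f)\mathbf h$ agrees with $f_j$ on $W$. Conjugating $\Delta(b)$ by this element and letting $l\to\infty$, we see that the set
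\[\bigl\{(f_jbf_j^{-1})_j\colon (f_j)\in\Gamma(W)^\N\bigr\}\]
is negligible. By Lemma \ref{l:eight}, applied in each coordinate, $\Gamma(W)^\N$ is negligible.

Cover $M$ by balls $V_1,\dots,V_r$, each contained in a translate of $W$ under $\Gamma$. Every group $\Gamma(V_i)^\N$ is negligible, so the projection $p_i$ onto its fixed vectors satisfies $\norm{p_i\xi_m-\xi_m}\to0$. By continuity, $p_i$ is the infimum over $j$ of the projections $P_{V_i}$ for the $j$-th factor of $\Gamma^\N$. By Lemma \ref{l:commute} the $p_i$ commute, and so $p_1\cdots p_r\neq0$. The range of this product is fixed by every factor, hence by $\Gamma^\N$. This is a contradiction.
\end{proof}

\section{Some open questions}

We do not know whether $\Gamma(M)$ can be chosen finitely presented, or whether every closed manifold of dimension at least two carries an infinite Kazhdan group of real analytic diffeomorphisms. Our generators are of a special form, and it is unclear whether an arbitrary finite subset of $\Diff_0(M)$ lies in a discrete Kazhdan subgroup. The proof of Theorem \ref{th:cube} depends on commuting orthogonal projections, and leaves open whether $\Gamma(M)$ has the fixed point property on every $L^p$ space with $2<p<\infty$.

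Pestov's question whether $\Gamma^\N$ fails to be strongly Kazhdan for some other infinite simple Kazhdan group $\Gamma$ is not settled by Theorem \ref{th:power}. The table below places the groups discussed above in the hierarchy of the Introduction. The row for $b(\N,\Gamma(M))$ comes from \cite{Pes}.

\medskip
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
Group & dense Kazhdan subgroup & strong $(T)$ & $(T)$\\
\hline\hline
$SO(n)$, $n\geq5$ & $\checkmark$ & $\checkmark$ & $\checkmark$\\ \hline
$\Diff_0(M)$, $\dim M\geq2$ & $\checkmark$ & $\checkmark$ & $\checkmark$\\ \hline
$\Gamma(M)^\N$ & ? & $\checkmark$ & $\checkmark$\\ \hline
$b(\N,\Gamma(M))$ & $\times$ & $\times$ & $\checkmark$\\ \hline
\end{tabular}
\end{center}
\medskip

\end{document}
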